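\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\Isom}{Isom}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fG}{\mathfrak G}
\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\bbA}{\mathbb A}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}

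\begin{document}

\title{Kuranishi families in non-archimedean geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every proper analytic space over a non-archimedean field, in any
characteristic and with any singularities, has a convergent semi-universal
deformation. This was conjectured by Iwanari in 2006. More generally, we show that
proper flat families form an analytic Artin stack, which has a smooth atlas without
boundary.
\end{abstract}
\maketitle

\section{Introduction}

The moduli theory of compact complex spaces rests on the existence of convergent
versal deformations. This is due to Kuranishi \cite{Ku} for manifolds and to Douady
\cite{Do} and Grauert \cite{Gr} for singular spaces; see \cite{Bi} for the openness of
versality. There is no such theorem for schemes, since already the formal versal
deformation of a K3 surface is not algebraizable. For a proper rigid analytic space,
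Iwanari \cite{Iw} constructed a formal versal deformation and, with a view towards
global moduli stacks, conjectured that it is the completion of an analytic family. We
prove this conjecture here, and we construct the global moduli stack as well.

We work in the following setting.

i) The field $k$ is complete for a nontrivial non-archimedean absolute value. Nothing
is assumed about its characteristic or its value group. We write $k^\circ$ for its
valuation ring and $\widetilde k$ for its residue field, and we fix $\pi\in k$ with
$0<|\pi|<1$. A \emph{space} is a Hausdorff strictly $k$-analytic space in the sense of
Berkovich \cite{Be}. Thus compact spaces are the same as quasi-compact quasi-separated
rigid spaces. \emph{Affinoid} means strictly affinoid, $\Sp C$ is the space attached to
an affinoid algebra $C$, and $\cH(t)$ is the completed residue field of a point $t$. A
space is \emph{good} if each point has an affinoid neighborhood.

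ii) A morphism is \emph{quasi-smooth} (resp., \emph{quasi-\'etale}) if it is smooth
(resp., \'etale) in the sense of rigid geometry. A morphism of good spaces is
\emph{smooth} (resp., \emph{\'etale}) in Berkovich's sense exactly when, in addition, it
has no boundary \cite[Cor.~5.4.8]{Du}. Spaces without boundary over $k$, such as the
open disc, are the analogues of complex spaces. The closed disc has a boundary.

iii) A \emph{family} over a space $T$ is a proper flat morphism $Y\to T$. By Temkin
\cite[\S4]{Te}, properness agrees with Kiehl's notion and with properness of formal
models. Families can be pulled back, and they can be glued along open covers and along
finite covers by affinoid domains. We denote by $\cM$ the resulting stack. Given
families over $U$ and $T$, the fiber product $U\times_\cM T$ is the functor of
isomorphisms between their pull-backs to $U\times T$.

iv) A family $\cX\to U$ is \emph{versal} if it has the following property. Let $Y\to T$
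be a family over a good space, $T_0\subset T$ a closed subspace, $g:T_0\to U$ a morphism
and $\alpha:g^*\cX\simeq Y|_{T_0}$ an isomorphism. Then near each point of $T_0$ the
pair $(g,\alpha)$ extends to an open subset of $T$. Note that this is a condition at all
points of $U$, rigid or not.

Our first result is the non-archimedean Kuranishi--Douady--Grauert theorem.

\begin{thm}\label{thm:K}
Let $X$ be a proper space over $k$. There are a space $K$ without boundary, a point
$0\in K(k)$ and a versal family $\cX\to K$ with fiber $X$ at $0$, such that the
Kodaira--Spencer map from $T_0K$ to the set of first order deformations of $X$ is
bijective. The germ of this family at $0$ is unique up to isomorphism.
\end{thm}

Applying iv) to Artinian $T$, we see that the completion of $\cX\to K$ at $0$ is a hull,
in the sense of Schlessinger \cite{Sch}, for the deformations of $X$. This is Iwanari's
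conjecture. For example, a K3 surface over $k$, whatever its reduction, lies in a versal
family over a polydisc of dimension $20$.

Theorem \ref{thm:K} will be deduced from the following global statement.

\begin{thm}\label{thm:M}
The stack $\cM$ is an analytic Artin stack without boundary. More precisely:

{\rm a)} For families $X,Y$ over a good space $S$, the functor $\Isom_S(X,Y)$ is
represented by a good space which is separated and without boundary over $S$.

{\rm b)} There are a space $U$ without boundary and a versal family $\cX\to U$ such
that, for every family $Y\to T$ over a good space, the morphism $U\times_\cM T\to T$ is
smooth and has a section on an open neighborhood of each point of $T$.
\end{thm}

In particular every family over a good space is locally induced from one fixed family,
whose base has no boundary even if $T$ has one.

Both theorems come down to constructing enough charts. Let $\cF$ be a stack, for the
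covers in iii), over an affinoid $S$. We will need the case $\cF=\cM$, $S=\Sp k$, and
the case of a Hilbert functor. A \emph{chart} is a morphism $U\to\cF$ from a good space
such that
\begin{equation}\label{eqn:chart}
U(C')\longrightarrow U(C)\times_{\cF(C)}\cF(C')
\end{equation}
is essentially surjective for each surjection $C'\to C$ of finite local $k$-algebras
with square-zero kernel. We speak of an \emph{\'etale chart} if $\cF$ is a sheaf of
sets and (\ref{eqn:chart}) is bijective. For morphisms of spaces, these lifting
properties characterize quasi-smooth and quasi-\'etale morphisms (see, e.g.,
\cite[\S1]{Mi}). So if $U$ is a chart and $U\times_\cF T$ is representable, then it is
quasi-smooth over $T$.

We make no estimates on Iwanari's power series. We reduce a formal model of the given
family modulo $\pi$, descend the result to a finitely generated ring, and thicken this
ring step by step until all lifting problems become solvable. The power series obtained
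in this way have integer coefficients, so they converge. Two difficulties remain. First,
a deformation of the generic fiber need not respect the chosen model. We show that it
does so after the model of the base has been enlarged in the nilpotent directions.
Second, the resulting charts have a boundary, and they induce a given family only on
affinoid domains, not on open sets. We produce one chart for each direction in the
Riemann--Zariski space of a point, by compactifying the family modulo $\pi$, and then we
glue these charts together. The compactified family has singular fibers in general, so
the argument needs singular schemes even when one starts from a smooth family.

The idea of taking the generic fiber of a versal deformation of the special fiber is due
to Conrad and Gabber \cite{CG}. They use it, also in a relative form, to spread out
proper rigid spaces over smaller fields; see \cite[\S13]{BMS}. Proposition
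\ref{prop:formal} below is a relative hull of this kind. Our proof of it uses coherent
functors in the manner of Hall \cite{Ha}, and is akin to the construction of
approximate charts in \cite{Lu}. The representability of the Hilbert functor by a rigid
space is also due to Conrad and Gabber (see \cite{AP}), so Theorem \ref{thm:M}\,a) is
essentially theirs. We include a proof because \cite{CG} is unpublished and because we
need the absence of boundary. Our gluing procedure is modeled on Temkin's work on
properness \cite{Te}, and relies on his reduction of germs and on an embedding theorem
of Ducros \cite{Du}.

Rigid analogues of Artin's criteria were given by Warner \cite{Wa} and by Mikami
\cite{Mi}. The criterion of \cite{Mi} takes convergent formally versal families as a
hypothesis. Mikami constructs them for equivariant bundles on the Fargues--Fontaine
curve, and reports on forthcoming work of R.~Li on convergent deformations over a point.
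We have not seen the manuscripts of Conrad--Gabber and of Li, and nothing below depends
on them. To our knowledge, Theorem \ref{thm:K} and Theorem \ref{thm:M}\,b) are new.

Section 2 contains the algebraic construction. In Section 3 we turn it into analytic
charts, and in Section 4 we remove their boundary and prove the two theorems. Trivially
valued fields and non-strict spaces are not considered in this paper.

\section{The formal construction}

\subsection{Pairs and their extensions}

A \emph{pair} $(C,Y)$ consists of a commutative ring $C$ and a flat $C$-scheme $Y$. A
morphism $(C,Y)\to(C^*,Y^*)$ is a ring homomorphism $C\to C^*$ together with an
isomorphism $Y\otimes_CC^*\simeq Y^*$. It is a \emph{thickening} if $C\to C^*$ is
surjective with nilpotent kernel. If $P\to Q$ is a morphism and $Q'\to Q$ is a
thickening, then the fiber product $P\times_QQ'$ exists and is a thickening of $P$. Its
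ring is the fiber product of the rings, over which flat schemes are the same as gluing
data of flat schemes \cite[Tag 07RS]{St}.

The aim of this section is the following result.

\begin{prop}\label{prop:formal}
Let $A$ be a finitely generated $\bbZ$-algebra and $X$ a proper flat $A$-scheme. There
are a ring
\[
R=\bbZ[y_1,\dots,y_a][[z_1,\dots,z_b]]/\mathfrak a\quad\text{with}\quad R/I=A,\quad
I=(z_1,\dots,z_b),
\]
and a compatible system $\fX$ of proper flat schemes over the rings $R/I^m$, beginning
with $X$, such that for every thickening of pairs $Q'\to Q$, every morphism
$(R,\fX)\to Q$ lifts to $Q'$.
\end{prop}

Here a morphism from $(R,\fX)$ means a morphism from its reduction modulo some $I^m$,
and $m$ may be increased freely.

Put $P_0=(A,X)$. Below, $P\to P_0$ denotes a thickening whose ring $B$ is finitely
generated, and $M$ denotes an arbitrary $A$-module. An \emph{extension} of $P$ by $M$ is
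a thickening $P'\to P$ whose kernel has square zero and is identified with $M$ as a
$B$-module. Base change along $B\to B\oplus M$ gives the trivial extension $P[M]$, and an
extension is trivial if and only if it has a section. For a linear map $g:M\to N$ we get
an extension $g_*P'$ by pushing out the ring and changing the base of the scheme. The
isomorphism classes of extensions form a functor $\Ex(P,M)$ of $M$. It commutes with
finite products, hence it is additive.

Let $\Der(P,M)$ be the module of sections of $P[M]\to P$. An element of it is a
derivation $B\to M$ together with a compatible derivation from the structure sheaf of
the scheme of $P$ to $\cO_X\otimes_AM$. Since $X$ is flat, $\Der(P,-)$ is left exact. We
will use two formal properties.

(E1) Let $Q'\to Q$ be a thickening with square-zero kernel $M$, and let $P\to Q$ be a
morphism for which the action of $B$ on $M$ factors through $A$. Its lifts to $Q'$ are
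the sections of the extension $P\times_QQ'$. If they exist, they form a torsor under
$\Der(P,M)$.

(E2) Let $P'$ be an extension of $P$ by a finite module $N$. An element
$\partial\in\Der(P',M)$ restricts to a linear map $g:N\to M$, and $\partial$ lies in the
submodule $\Der(P,M)$ if and only if $g=0$. In any case $g_*P'$ is trivial, because
$\partial$ gives a morphism $P'\to P[M]$ over $P$ which induces $g$ on the kernels.

\begin{lem}\label{lem:rep}
The functor $\Der(P,-)$ is represented by a finite $A$-module. If it is exact, then
$\Ex(P,-)$ is also represented by a finite $A$-module.
\end{lem}

\begin{proof}
Call a functor \emph{coherent} if it is the cokernel of the map
$\Hom(N',-)\to\Hom(N,-)$ induced by a homomorphism $u:N\to N'$ of finite $A$-modules.
Coherent functors are stable under kernels, cokernels and extensions \cite{Au}. On
injective modules such a functor agrees with $\Hom(\ker u,-)$. Hence a left exact
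coherent functor is represented by the finite module $\ker u$.

Put $\mathsf T^i(M)=\Ext^i_X(L_{X/A},\cO_X\otimes_AM)$, where $L_{X/A}$ is the cotangent
complex. Since $X$ is proper and flat, there is a perfect complex $\mathsf K$ with
$\mathsf T^i(M)=H^i(\mathsf K\otimes^{\mathbf L}M)$ for $i\le2$ \cite[Tag 08IF]{St}. So
these three functors are coherent. Let $\Der(B,M)$ and $\Ex(B,M)$ be the modules of
derivations and of square-zero extensions of the ring $B$. If
$B=\bbZ[x_1,\dots,x_e]/J$, they are the kernel and the cokernel of
$M^e\to\Hom_A(J/J^2\otimes_BA,M)$, so they are coherent too. The deformation theory of
flat schemes \cite[III.2.1.3.3]{Il} gives an exact sequence, functorial in $M$,
\begin{multline*}
0\to\mathsf T^0(M)\to\Der(P,M)\to\Der(B,M)\to\mathsf T^1(M)\\
\to\Ex(P,M)\to\Ex(B,M)\to\mathsf T^2(M).
\end{multline*}
Here $\mathsf T^1(M)$ classifies the flat lifts to $B\oplus M$, and the last arrow is the
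obstruction to lifting. Thus $\Der(P,-)$ and $\Ex(P,-)$ are coherent. This proves the
first assertion, and for the second we must show that $\Ex(P,-)$ is left exact.

Let $0\to M_1\to M_2\to M_3\to0$ be exact and let $P'$ be an extension by $M_2$. Its
push-out to $M_3$ is the quotient $P'/M_1$. Each section $\sigma$ of $P'/M_1$ gives an
extension
\[
P'_\sigma=P\times_{\sigma,\,P'/M_1}P'
\]
by $M_1$ with push-out $P'$, and all extensions by $M_1$ with push-out $P'$ arise in
this way. This proves exactness at $\Ex(P,M_2)$. If $P'=P[M_2]$, then
$\sigma\in\Der(P,M_3)$ lifts to $\Der(P,M_2)$ by hypothesis, so $P'_\sigma$ has a section.
This proves that $\Ex(P,M_1)\to\Ex(P,M_2)$ is injective.
\end{proof}

\subsection{The first thickening}

\begin{lem}\label{lem:first}
There is an extension $P_1$ of $P_0$ by a finite module such that $\Der(P_1,-)$ is
exact.
\end{lem}

\begin{proof}
Let $d\in\Der(P_0,\Omega)$ be the universal element given by Lemma \ref{lem:rep}. Choose
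a surjection $q:F\to\Omega$ from a finite free module, with kernel $N$. Then
\[
P_1=P_0\times_{d,\,P_0[\Omega]}P_0[F]
\]
is an extension of $P_0$ by $N$. The second projection defines an element
$\delta\in\Der(P_1,F)$ such that $q\delta=d$ and $\delta|_N$ is the inclusion. We claim
that every $\partial\in\Der(P_1,M)$ has the form $h\delta$ with $h\in\Hom(F,M)$. Since
$F$ is free, this will show that $\Der(P_1,-)$ preserves surjections.

Push out $0\to N\to F\to\Omega\to0$ along $\partial|_N$. We get an exact sequence
\[
0\to M\xrightarrow{\,j\,}F'\xrightarrow{\,p\,}\Omega\to0
\]
and a map $i:F\to F'$ with $pi=q$ and $i|_N=j\partial|_N$. The derivation
$i\delta-j\partial$ vanishes on $N$. By (E2) it equals $\sigma d$ for some linear
$\sigma:\Omega\to F'$. Applying $p$ gives $d=p\sigma d$, so $p\sigma$ is the identity.
Then $p(i-\sigma q)=0$, so $i-\sigma q=jh$ for some $h:F\to M$. Finally
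$j\partial=(i-\sigma q)\delta=jh\delta$, whence $\partial=h\delta$.
\end{proof}

\subsection{The tower of universal extensions}

\begin{proof}[Proof of Proposition \ref{prop:formal}]
Suppose that $P_n$ has been constructed for some $n\ge1$ and that $\Der(P_n,-)$ is
exact. By Lemma \ref{lem:rep} there is a universal extension $P_{n+1}$ of $P_n$, by a
finite module. If $g_*P_{n+1}$ is trivial then $g=0$, so (E2) gives
\begin{equation}\label{eqn:der}
\Der(P_{n+1},-)=\Der(P_n,-)\qquad(n\ge1),
\end{equation}
and the construction can be continued. Every extension of $P_n$ is a push-out of
$P_{n+1}$. Therefore:

$(*)$ in the situation of (E1) with $P=P_n$, $n\ge1$, the composite
$P_{n+1}\to P_n\to Q$ lifts to $Q'$.

Let $B_n$ be the ring of $P_n$ and $I_n=\ker(B_n\to A)$. Then $I_n^{n+1}=0$. Consider an
arbitrary thickening $Q'\to Q$, with kernel $J$, and a morphism $P_n\to Q$. We claim that
$P_N\to Q$ lifts to $Q'$ for large $N$. It suffices to treat the case $J^2=0$. Then the
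ideals $I_n^jJ$ form a finite filtration of $J$ whose quotients are $A$-modules, and the
claim follows by repeated use of $(*)$.

It remains to show that the tower $(P_n)$ is adic. We claim that
\begin{equation}\label{eqn:adic}
\ker(B_N\to B_m)\subset I_N^m\qquad(1\le m\le N).
\end{equation}
This is clear for $m=1$. Suppose that it holds for some $m<N$, and put $Q_j=P_N/I_N^j$.
The projection $P_N\to Q_m$ factors through $P_m$, so $(*)$ gives a lift
$\lambda:P_{m+1}\to Q_{m+1}$. The composite of $\lambda$ with $P_N\to P_{m+1}$ and the
projection $P_N\to Q_{m+1}$ lift the same morphism. By (E1) they differ by an element of
$\Der(P_N,I_N^m/I_N^{m+1})$. By (\ref{eqn:der}) this element comes from $P_{m+1}$, so we
can correct $\lambda$ to make the two lifts equal. Then the projection $P_N\to Q_{m+1}$
factors through $P_{m+1}$, which is (\ref{eqn:adic}) for $m+1$.

By (\ref{eqn:adic}), the pair $P_N/I_N^m$ does not depend on $N\ge m$. Since also
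$I_m^{m+1}=0$, these pairs form a system which is pro-isomorphic to $(P_n)$, and so has
the same lifting property. Let $\fX$ be the system of their schemes and $R$ the limit of
their rings. Choose $y_i\in R$ lifting generators of $A$, and $z_j\in R$ lifting
generators of the finite module $I_2/I_2^2$. The $z_j$ generate each of the nilpotent
ideals $I_N/I_N^m$. Hence $R$ is a quotient of $\bbZ[y][[z]]$ and $R/(z)^m=B_N/I_N^m$.
The schemes of $\fX$ are proper because $X$ is.
\end{proof}

\section{Passage to the generic fiber}

\subsection{The analytic family}

We use Raynaud's theory of formal models \cite{BL1,BL2}. An \emph{admissible} algebra is
a quotient of some $k^\circ\langle x_1,\dots,x_e\rangle$ without $\pi$-torsion. It is
automatically topologically of finite presentation. A \emph{model} of an affinoid algebra
$C$ is an admissible subalgebra $C_0$ with $C_0[1/\pi]=C$. Any two models, and any
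finite set of power-bounded elements, lie in a common model. The generic fiber of a
formal scheme $\fY$ is denoted by $\fY_\eta$.

For each $(A,X)$ as in Proposition \ref{prop:formal}, fix $(R,\fX)$. The elements of
$\bbZ[y][[z]]$ converge for $|y_i|\le1$, $|z_j|<1$, so we can define a good space
\[
U(A,X)=\{(y,z):\ |y_i|\le1,\ |z_j|<1,\ f(y,z)=0\text{ for all }f\in\mathfrak a\},
\]
with the possibly non-reduced structure given by $\mathfrak a$. A morphism
$\Sp C\to U(A,X)$ is the same as a continuous homomorphism from $R$ to a sufficiently
large model $C_0$ of $C$. Base change then gives a proper flat formal $C_0$-scheme
$\fX_{C_0}$, whose generic fiber is a family over $\Sp C$. This family does not depend on
$C_0$ and is compatible with base change. We thus obtain a family over $U(A,X)$, that is,
a morphism $U(A,X)\to\cM$.

If $\fY$ is a flat formal scheme over an admissible algebra $C_0$, a morphism
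$(R,\fX)\to(C_0,\fY)$ will mean a compatible system of morphisms to its reductions
modulo $\pi^n$.

\begin{lem}\label{lem:adic}
{\rm a)} Every morphism from $(R,\fX)$ to the reduction of $(C_0,\fY)$ modulo $\pi$ lifts
to $(C_0,\fY)$.

{\rm b)} Let $C_0'\to C_0$ be a surjection of admissible algebras with square-zero
kernel, and let $\fY'$ be a flat lift of $\fY$ to $C'_0$. Then every morphism
$(R,\fX)\to(C_0,\fY)$ lifts to $(C_0',\fY')$.
\end{lem}

\begin{proof}
Let $Q_n$ and $Q'_n$ be the reductions modulo $\pi^n$. Apply Proposition
\ref{prop:formal} successively to the thickenings $Q_{n+1}\to Q_n$ $(n\ge1)$ for a), and
to the thickenings $Q'_{n+1}\to Q_{n+1}\times_{Q_n}Q'_n$ $(n\ge0)$ for b).
\end{proof}

\subsection{Models of infinitesimal deformations}

Let $C'\to C$ be a surjection of affinoid algebras whose kernel $M$ has square zero, and
let $C_0$ be a model of $C$. Lifts of power-bounded elements of $C$ are power-bounded.
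So generators of $M$ and lifts of topological generators of $C_0$ topologically generate
a model $C'_0$ of $C'$ which maps onto $C_0$. The kernel $M_0=M\cap C_0'$ is a finite
$C_0$-module. Put
\[
M_n=\pi^{-n}M_0,\qquad C'_n=C'_0+M_n .
\]
Each $C'_n$ is a model of $C'$, and it is an extension of the same ring $C_0$ by $M_n$.

\begin{lem}\label{lem:model}
Let $\fY$ be a quasi-compact separated admissible formal scheme, flat over $C_0$. Let
$Y'$ be a space, flat over $C'$, with $Y'\otimes_{C'}C=\fY_\eta$. Then for all large $n$
there is a formal model $\fY'$ of $Y'$, flat over $C_n'$, with
$\fY'\otimes_{C_n'}C_0=\fY$.

Moreover, let $\fZ$ be an admissible formal scheme and $g:Y'\to\fZ_\eta$ a morphism whose
restriction to $\fY_\eta$ comes from a morphism $\fY\to\fZ$. Then for all large $n$, $g$
comes from a morphism $\fY'\to\fZ$.
\end{lem}

\begin{proof}
Let $\Spf D$ be an affine open of $\fY$. The corresponding domain of $Y'$ is a nilpotent
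thickening of an affinoid, so it is an affinoid $\Sp D'$. By flatness we have an exact
sequence
\[
0\to D\otimes_{C_0}M\to D'\to D[1/\pi]\to0 .
\]
Since $D$ is flat over $C_0$, each $D\otimes M_n$ is a submodule of $D\otimes M$. It is
open for the canonical topology of this finite $D'$-module, which is the topology induced
from $D'$.

Lift topological generators of $D$ to $D'$, and let $E\subset D'$ be the image of the
resulting map $C'_0\langle x_1,\dots,x_e\rangle\to D'$. It is a bounded subring which
maps onto $D$. Put
\[
D_n=E+D\otimes M_n .
\]
This is a model of $D'$ and a $C_n'$-algebra. The bounded set $E\cap(D\otimes M)$ lies in
$D\otimes M_n$ for large $n$. For such $n$ we have $D_n/M_nD_n=D$, and
$M_n\otimes_{C_0}D\to D_n$ is injective. By the flatness criterion for a nilpotent ideal,
$D_n$ is flat over $C_n'$.

Let $\Sigma\subset D'$ be a bounded set which maps into $D$. Each element of $\Sigma$
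differs from an element of $E$ by an element of the bounded set
$(\Sigma-E)\cap(D\otimes M)$. Hence
\begin{equation}\label{eqn:bounded}
\Sigma\subset D_n\quad\text{for all large }n .
\end{equation}

Now take a finite affine open cover of $\fY$, and carry out this construction on its
members and on their double and triple intersections. For each inclusion
$\Spf D^*\subset\Spf D$ among these, (\ref{eqn:bounded}) applied to the image of $E$
shows that restriction maps $D_n$ into $D_n^*$ for large $n$. The morphism
$\Spf D_n^*\to\Spf D_n$ of flat formal $C_n'$-schemes is an open immersion modulo the
nilpotent ideal $M_n$, hence it is an open immersion. So the $\Spf D_n$ glue to the
required model $\fY'$.

For the last assertion, choose the cover so that each member maps into an affine open
$\Spf G$ of $\fZ$, and apply (\ref{eqn:bounded}) to the image of $G$ in $D'$.
\end{proof}

\begin{prop}\label{prop:chart}
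The morphism $U(A,X)\to\cM$ is a chart.
\end{prop}

\begin{proof}
Let $\Sp C\to U(A,X)$ be given by $R\to C_0$, and let $Y'$ be a family over $C'$ with an
isomorphism $Y'\otimes C\simeq(\fX_{C_0})_\eta$. Lemma \ref{lem:model}, applied to
$\fY=\fX_{C_0}$, gives a flat model $\fY'$ of $Y'$ over some $C_n'$ which lifts $\fY$. By
Lemma \ref{lem:adic}\,b), the morphism $(R,\fX)\to(C_0,\fY)$ lifts to $(C_n',\fY')$. On
generic fibers this gives a lift $\Sp C'\to U(A,X)$, together with an isomorphism from
the induced family to $Y'$ which extends the given one.
\end{proof}

\subsection{Charts in all directions}

Let $t$ be a point of a space $T$, and let $\kappa(t)$ be the residue field of the valued
field $\cH(t)$. Let $\bbP_t$ be the set of valuations $v$ of $\kappa(t)$ whose ring
$\cO_v$ contains $\widetilde k$. The subsets
\[
\bbP_t\{f_1,\dots,f_m\}=\{v:\ f_1,\dots,f_m\in\cO_v\},\qquad f_j\in\kappa(t)^\times,
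\]
are called \emph{affine}. They are quasi-compact and form a basis of the topology of
$\bbP_t$.

Suppose that a domain of $T$ containing $t$ is mapped to a good space $U$, and let $u$ be
the image of $t$. Choose an affinoid neighborhood $\Sp C$ of $u$ and a model $C_0$. We
denote by $\rho(U)\subset\bbP_t$ the affine set of those $v$ for which $\cO_v$ contains
the image of $C_0$. It does not depend on these choices: it is the inverse image of
Temkin's reduction of the germ $(U,u)$ under the surjection $\bbP_t\to\bbP_u$. We will
use the following results of \cite[\S\S2--4]{Te}.

(R1) For a morphism $U\to S$ of good spaces we have $\rho(U)\subset\rho(S)$. Equality
holds if and only if the morphism has no boundary in a neighborhood of $u$.

(R2) We have $\rho(U_1\times_SU_2)=\rho(U_1)\cap\rho(U_2)$.

(R3) If $\cH(u)=\cH(t)$, then every affine subset of $\rho(U)$ equals $\rho(U')$ for some
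affinoid domain $U'\subset U$ containing $u$.

(R4) Let $V=V_1\cup V_2$ be a space, where $V_1$, $V_2$ and $V_1\cap V_2$ are affinoid
domains containing the image $u$ of $t$, and $\cH(u)=\cH(t)$. Suppose that
$\rho(V_1\cap V_2)=\rho(V_1)\cap\rho(V_2)$ and that $\rho(V_1)\cup\rho(V_2)$ is affine.
Then $u$ has an affinoid neighborhood $V'$ in $V$, and $\rho(V')=\rho(V_1)\cup\rho(V_2)$.

The last statement is Temkin's criterion for goodness \cite[Thm.~3.1]{Te}.

\begin{prop}\label{prop:cover}
Let $Y\to T$ be a family over an affinoid, and let $t\in T$. There are an affinoid domain
$T'$ containing $t$, finitely many charts $U_i\to\cM$, and morphisms $T'\to U_i$
inducing $Y|_{T'}$, such that the sets $\rho(U_i)$ cover $\bbP_t$.
\end{prop}

\begin{proof}
By the flattening theorem \cite[Thm.~5.2]{BL2}, the morphism $Y\to T$ has a flat formal
model, and this model is proper. Restrict it to an affine open $\Spf C_0$ of the base
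which contains the specialization of $t$, and call the result $\fY$. By noetherian
approximation \cite[8.10.5, 11.2.6]{EGA}, the reduction of $\fY$ modulo $\pi$ is the base
change of a proper flat scheme $X$ over a finitely generated ring $A$.

Embed $\Spec A$ as an open subscheme of a projective $\bbZ$-scheme $\overline S$. By
Nagata's compactification theorem, $X$ extends to a proper scheme $\overline X$ over
$\overline S$. After blowing up $\overline S$ outside $\Spec A$ and taking the strict
transform, we may assume that $\overline X\to\overline S$ is flat \cite[I.5.2.2]{RG}.

Let $\xi$ be the composite $\Spec\kappa(t)\to\Spec C_0/\pi\to\overline S$. Take a finite
affine open cover of $\overline S$. Let $\Spec A_i$ be those of its members which contain
$\xi$, and let $X_i$ be the restriction of $\overline X$ to $\Spec A_i$. Shrink
$\Spf C_0$ around the specialization of $t$ so that $\Spec C_0/\pi$ maps into every
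$\Spec A_i$. We then have morphisms from each $(A_i,X_i)$ to the reduction of $(C_0,\fY)$
modulo $\pi$. By Lemma \ref{lem:adic}\,a) they yield morphisms
\[
T'=\Sp C_0[1/\pi]\longrightarrow U_i=U(A_i,X_i)
\]
inducing $Y|_{T'}$. The $U_i$ are charts by Proposition \ref{prop:chart}.

The space $U_i$ has no boundary over the closed unit polydisc with coordinates $y$, and
these coordinates generate $A_i$. By (R1), $\rho(U_i)$ consists of the $v$ for which
$\cO_v$ contains the image of $A_i$. Since $\overline S$ is proper over $\bbZ$, for each
$v\in\bbP_t$ the morphism $\xi$ extends to $\Spec\cO_v$. A member of the cover which
contains the image of the closed point contains the whole image, and in particular $\xi$.
So it is some $\Spec A_i$, and $v\in\rho(U_i)$.
\end{proof}

\section{Removal of the boundary}

\subsection{Gluing of charts}

Let $\cF$ be a stack over an affinoid $S$. In this subsection we assume:

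(D) For good spaces $U,V$ mapping to $\cF$, the functor $U\times_\cF V$ is represented by
a good space without boundary over $U\times_SV$.

Fix an affinoid $T$, a morphism $T\to\cF$ and a point $t\in T$. A \emph{lift} is a chart
$U\to\cF$ together with a factorization $T'\to U\to\cF$ of the given morphism on some
affinoid domain $T'$ containing $t$. We allow ourselves to shrink $T'$. Each lift has an
associated set $\rho(U)\subset\rho(S)\subset\bbP_t$.

\begin{prop}\label{prop:glue}
Suppose that there are lifts $U_1,\dots,U_r$ with $\bigcup_i\rho(U_i)=\rho(S)$. Then
there is a lift $U$ without boundary over $S$. If the $U_i$ are \'etale charts, then $U$
can be taken to be an \'etale chart.
\end{prop}

We will use the following theorem of Ducros \cite[Thm.~5.4.6]{Du}: \emph{if $W\to U$ is a
quasi-smooth morphism of good spaces, then each point of $W$ has an affinoid neighborhood
which is $U$-isomorphic to an affinoid domain of a smooth $U$-space $U'$.} If $W\to U$ is
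quasi-\'etale, then $U'$ has relative dimension $0$ at the point, so it can be taken
\'etale over $U$. With this observation, all the charts constructed below are \'etale
when the $U_i$ are.

\begin{proof}
Call a lift \emph{tight} if the image $u$ of $t$ satisfies $\cH(u)=\cH(t)$.

\emph{Step 1: we may assume that the $U_i$ are tight.} Let
$W=U_1\times_\cF\dots\times_\cF U_r$. The lifts define a morphism $T'\to W$. Let $w$ be
the image of $t$. Each projection $W\to U_i$ is quasi-smooth, so an affinoid neighborhood
$W_0$ of $w$ embeds as a domain in a smooth $U_i$-space $U_i'$, for every $i$. The $U_i'$
are tight lifts for $(W_0,w)$, and $\rho(U_i')=\rho(U_i)$ by (R1). They satisfy the
covering hypothesis in $\bbP_w$, since $\bbP_t\to\bbP_w$ is surjective. A lift for
$(W_0,w)$ gives a lift for $(T,t)$ by composition, so we may replace $(T,t)$ by
$(W_0,w)$.

Say that an affine subset of $\bbP_t$ is \emph{realized} if it equals $\rho(U)$ for some
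tight lift. By (R3), an affine subset of a realized set is realized. By (R1) it suffices
to show that $\rho(S)$ is realized.

\emph{Step 2: if $\cA_1,\cA_2$ are realized and $\cA_1\cup\cA_2$ is affine, then
$\cA_1\cup\cA_2$ is realized.} Let $V_1,V_2$ be tight lifts realizing $\cA_1,\cA_2$. Put
$W=V_1\times_\cF V_2$, and let $w$ be the image of $t$. Then $\cH(w)=\cH(t)$, and
\[
\rho(W)=\cA_1\cap\cA_2
\]
by (D), (R1) and (R2). For $i=1,2$, embed an affinoid neighborhood $W_0$ of $w$ as a
domain in a smooth $V_i$-space, and let $V_i'$ be an affinoid neighborhood of $w$ in the
latter. Shrinking the neighborhood $W_0$, we may assume that it is an affinoid domain in
both $V_1'$ and $V_2'$. The $V_i'$ are charts, and $\rho(V_i')=\cA_i$ by (R1).

Glue $V_1'$ and $V_2'$ along $W_0$ \cite[Prop.~1.3.3]{Be} to obtain a compact $S$-space
$V$. By the definition of $W$, the morphisms $V_i'\to\cF$ come with an isomorphism over
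$W_0$, so they glue to a morphism $V\to\cF$. It has the lifting property
(\ref{eqn:chart}), because any morphism from the spectrum of a finite local algebra to
$V$ factors through $V_1'$ or $V_2'$. By (R4), the point $w$ has an affinoid neighborhood
$V'$ in $V$ with $\rho(V')=\cA_1\cup\cA_2$. After shrinking $T'$, the morphism $T'\to W$
lands in $W_0\cap V'$, and this makes $V'$ a tight lift.

\emph{Step 3: refinement of the cover.} This is Tate's reduction to Laurent covers. Write
$\rho(U_i)=\bbP_t\{f_{i1},\dots,f_{in_i}\}$ and put $f_{i0}=1$. Let $G$ be the set of
products $f_{1j_1}\cdots f_{rj_r}$, and let $G'\subset G$ consist of those with at least
one $j_i$ equal to $0$. Let $h_1,\dots,h_m$ be all the ratios of elements of $G'$. For
$0\le l\le m$ and $e\in\{\pm1\}^l$, consider the affine set
\[
\cL_e=\rho(S)\cap\bbP_t\{h_1^{e_1},\dots,h_l^{e_l}\}.
\]
Suppose that $l=m$. The relation ``$|g|_v\le|g'|_v$ for all $v\in\cL_e$'' is then a total
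preorder on $G'$. Let $g$ be a greatest element. Each $v\in\cL_e$ lies in some
$\rho(U_s)$, and replacing the $s$-th factor of a product by $1$ does not decrease its
absolute value at $v$. So $g$ dominates all of $G$ on $\cL_e$. Choose $i$ such that the
$i$-th factor of $g$ is $f_{i0}$. Then $f_{ij}g\in G$ for all $j$, which gives
$\cL_e\subset\rho(U_i)$. Hence $\cL_e$ is realized when $l=m$.

For $l<m$ we have $\cL_e=\cL_{(e,1)}\cup\cL_{(e,-1)}$. By Step 2 and descending induction
on $l$, all the $\cL_e$ are realized. For $l=0$ this is the set $\rho(S)$.
\end{proof}

\subsection{The Hilbert functor and the diagonal}

To apply Proposition \ref{prop:glue} to $\cM$ we must verify (D). For this we first apply
it to a Hilbert functor. Let $Z\to S=\Sp B$ be a proper morphism. For an $S$-space $T$,
let $H(T)$ be the set of closed subspaces of $Z\times_ST$ which are flat over $T$. By
descent of coherent ideals, $H$ is a sheaf for covers by analytic domains and for \'etale
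covers.

\begin{prop}\label{prop:hilb}
The functor $H$ is represented by a good space, separated and without boundary over $S$.
\end{prop}

\begin{proof}
Choose a proper admissible model $\fZ\to\Spf B_0$, and let $H_n$ be the Hilbert functor
of its reduction modulo $\pi^n$. It is a separated algebraic space, locally of finite
presentation over $B_0/\pi^n$, and it satisfies the valuative criterion of properness
(\cite{Ar}, \cite[Tags 0D01, 0DM5]{St}). For an admissible $B_0$-algebra $C_0$, the set
$\widehat H(C_0)=\varprojlim H_n(C_0/\pi^n)$ consists of the closed formal subschemes of
$\fZ_{C_0}$ which are flat over $C_0$. These have no $\pi$-torsion, so the map
\begin{equation}\label{eqn:inj}
\widehat H(C_0)\longrightarrow H(\Sp C_0[1/\pi])
\end{equation}
is injective. By flattening \cite[Thm.~4.1]{BL2}, each element of $H(T)$, with $T$
affinoid, lies in the image of such maps on the members of a finite affinoid cover of
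$T$.

\emph{Step 1: the diagonal of $H$ is a closed immersion.} Since the $H_n$ are separated,
two elements of $\widehat H(C_0)$ determine an ideal $\mathfrak c\subset C_0$ such that
they become equal over an admissible $C_0$-algebra if and only if $\mathfrak c$ maps to
zero in it. By the injectivity of (\ref{eqn:inj}), the locus where their generic fibers
agree is the closed subspace defined by $\mathfrak c$. These subspaces glue. So
$U\times_HV$ is a closed subspace of $U\times_SV$, and $H$ satisfies (D).

\emph{Step 2: \'etale charts.} Let $V_1\to H_1$ be an \'etale morphism with $V_1$ affine.
It lifts uniquely to \'etale morphisms $V_n\to H_n$. We have $V_n=\Spec D/\pi^n$ for a
$B_0$-algebra $D$ topologically of finite type, and the universal subschemes give a
morphism $V=\Sp D[1/\pi]\to H$. We claim that it is an \'etale chart.

Let $C'\to C$ be as in (\ref{eqn:chart}). Let $D\to C_0\subset C$ be a homomorphism,
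inducing $\fG\in\widehat H(C_0)$, and let $\Gamma'\in H(C')$ lift $\fG_\eta$. For large
$n$, the image of $B_0$ lies in $C_n'$ by (\ref{eqn:bounded}), and Lemma \ref{lem:model}
gives a flat model $\fG'$ of $\Gamma'$ over $C_n'$ with a morphism $\fG'\to\fZ_{C_n'}$.
This morphism is a closed immersion, because it is one modulo $M_n$. So $\fG'$ is an
element of $\widehat H(C_n')$ lifting $\fG$. As the morphisms $V_j\to H_j$ are \'etale, it
is induced by a unique lift $D\to C_n'$. Any other lift $D\to C'$ inducing $\Gamma'$ takes
values in $C_n'$ for large $n$, again by (\ref{eqn:bounded}). By the injectivity of
(\ref{eqn:inj}) it induces $\fG'$, so it equals the first lift. This proves the claim.

\emph{Step 3: these charts cover all directions.} Let $T=\Sp C_0[1/\pi]\to H$ come from
an element of $\widehat H(C_0)$, and let $t\in T$. We get a morphism
$\xi:\Spec\kappa(t)\to H_1$. For each $v\in\rho(S)$, it extends to $\Spec\cO_v$, and hence
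to the spectrum of a finitely generated $B_0$-subalgebra of $\cO_v$. By the
quasi-compactness of $\rho(S)$, finitely many such subalgebras serve for all $v$. So we
can choose $V_1\to H_1$ as in Step 2 whose image contains the images of all the
$\Spec\cO_v$.

The scheme $E=V_1\times_{H_1}\Spec C_0/\pi$ is affine and \'etale over $C_0/\pi$. Suppose
that its fiber over $\kappa(t)$ has $r$ geometric points. Together they form a point of
the $r$-fold fiber power of $E$, with values in a finite separable extension $\kappa'$ of
$\kappa(t)$. This fiber power lifts to an \'etale formal scheme $\Spf C_0^*$ over
$\Spf C_0$. Let $L$ be the unramified extension of $\cH(t)$ with residue field $\kappa'$.
By Hensel's lemma our point lifts to a $C_0$-homomorphism $C_0^*\to L^\circ$. This gives a
point $t^*$ of $T^*=\Sp C_0^*[1/\pi]$ above $t$. The $r$ projections lift to morphisms
$g_1,\dots,g_r:T^*\to V$ over $H$. By construction, the fiber of $E$ over $\kappa(t^*)$
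consists of $r$ rational points, which are the reductions of the $g_i$.

Let $v\in\rho(S)\subset\bbP_{t^*}$. The scheme $V_1\times_{H_1}\Spec\cO_v$ is \'etale and
surjective over $\cO_v$, and its generic fiber consists of these $r$ points. Its local
ring at a point of the closed fiber is a normal domain with fraction field $\kappa(t^*)$
which dominates $\cO_v$, so it equals $\cO_v$. Therefore the reduction of some $g_i$ maps
$D$ into $\cO_v$. Thus the lifts $g_1,\dots,g_r$ satisfy the hypothesis of Proposition
\ref{prop:glue} at $t^*$. We obtain an \'etale chart $U\to H$, without boundary over $S$,
such that $U\times_HT$ has a point above $t$. We may take $U$ open in an affinoid.

\emph{Step 4: the quotient.} Let $U$ now be the disjoint union of all such charts, one
from each isomorphism class. For good $T\to H$, the morphism $U\times_HT\to T$ is
quasi-\'etale, surjective by Step 3, and without boundary by Step 1. So it is an \'etale
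cover. In particular $U\times_HU$ is an \'etale equivalence relation on $U$, with quotient
sheaf $H$, and it is closed in $U\times U$. By a theorem of Conrad and Temkin
\cite[Thm.~1.2.2]{CT}, the quotient of a good strictly analytic space by a closed \'etale
equivalence relation is a separated good strictly analytic space. So $H$ is representable.
At each point of $U$ we have $\rho(S)=\rho(U)\subset\rho(H)\subset\rho(S)$, so $H$ has no
boundary over $S$ by (R1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:M}\,{\rm a)}]
The question is local on $S$, so let $S$ be affinoid. Let $H$ be the Hilbert space of
$X\times_SY$ and let $\Gamma$ be the universal subspace. Then $\Isom_S(X,Y)$ is the
subfunctor of $H$ on which both projections of $\Gamma$ are isomorphisms. We show that
this condition is open.

Consider the projection $g:\Gamma\to X_H$. Remove from $H$ the images of the supports of
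$\Omega_{\Gamma/X_H}$ and of the kernel and cokernel of $\cO_{X_H}\to g_*\cO_\Gamma$. By
Kiehl's finiteness theorem, what remains is a Zariski open set $H^\circ$. Over $H^\circ$
the morphism $g$ is finite, and then an isomorphism. Conversely, if the fiber of $g$ at a
rigid point of $H$ is an isomorphism, then this point lies in $H^\circ$, by Nakayama's
lemma and the flatness of $\Gamma$. Hence $T\to H$ factors through $H^\circ$ if and only if
$g_T$ is an isomorphism. The other projection is treated in the same way.
\end{proof}

\subsection{The atlas and the Kuranishi family}

\begin{lem}\label{lem:section}
Let $W\to T$ be a smooth morphism of good spaces, and let $w$ be a point above $t$ with
$\cH(w)=\cH(t)$. Then there is a section on an open neighborhood of $t$. If $s_0$ is a
section over a closed subspace $T_0$ and $s_0(t)=w$, then the section can be chosen to
agree with $s_0$ on $T_0$ near $t$.
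\end{lem}

\begin{proof}
Near $w$ there is an \'etale $T$-morphism $W\to\bbA^n_T$. It induces a trivial extension
of completed residue fields at $w$, so it is a local isomorphism at $w$
\cite[Thm.~3.4.1]{Be}. We may therefore assume that $W$ is open in $\bbA^n_T$. The point
$w$ has coordinates in $\cH(t)$, in which the image of $\cO_{T,t}$ is dense. Approximating
these coordinates, we get a local section of $\bbA^n_T$ which takes $t$, and hence a
neighborhood of $t$, into $W$. In the second case, lift the coordinates of $s_0$ from
$\cO_{T_0,t}$ to $\cO_{T,t}$ instead.
\end{proof}

Let $U\to\cM$ be a chart without boundary and $Y\to T$ a family over a good space. By
Theorem \ref{thm:M}\,a), the space $U\times_\cM T$ has no boundary over $U\times T$, hence
none over $T$. It is also quasi-smooth over $T$, so it is smooth over $T$. The pairs
$(g,\alpha)$ in the definition of versality are its sections over $T_0$. Lemma
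\ref{lem:section} therefore shows that \emph{the family over a chart without boundary is
versal}.

\begin{proof}[Proof of Theorem \ref{thm:M}\,{\rm b)}]
Let $U$ be the disjoint union of all charts of $\cM$ which have no boundary and are open
in an affinoid, one from each isomorphism class. Only the existence of local sections
remains to be proved. Let $t\in T$; we may assume that $T$ is affinoid. By part a), $\cM$
satisfies (D) over $S=\Sp k$, and here $\rho(S)=\bbP_t$. Propositions \ref{prop:cover} and
\ref{prop:glue} give a section of $U\times_\cM T\to T$ over an affinoid domain containing
$t$. Its value $w$ at $t$ satisfies $\cH(w)=\cH(t)$. Lemma \ref{lem:section} now gives a
section on an open neighborhood of $t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
By Theorem \ref{thm:M}\,b) with $T=\Sp k$, there are a chart $U$ without boundary and a
point $0\in U(k)$ with fiber $X$. Let $W=U\times_\cM U$, with its smooth projections
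$p_1,p_2$ and its identity section $\epsilon$. Every first order deformation of $X$ is
induced by a vector of $T_0U$. Two vectors induce isomorphic deformations if and only if
they are the two projections of a vector of $T_{\epsilon(0)}W$. Subtracting a vector in
the image of $d\epsilon$, we see that this holds if and only if their difference lies in
\[
N=dp_1(\ker dp_2)\subset T_0U .
\]
Shrinking $U$, choose a morphism $g:U\to\bbA^e$ with $g(0)=0$ whose differential
restricts to an isomorphism $N\to k^e$. Put $K=g^{-1}(0)$. Then $K$ has no boundary and
$T_0K$ is a complement of $N$, so the Kodaira--Spencer map of $K$ is bijective.

By the Jacobian criterion, $(p_2,g\circ p_1):W\to U\times\bbA^e$ is smooth at
$\epsilon(0)$. Its base change $K\times_\cM U\to U$ is therefore smooth near $\epsilon(0)$.
After shrinking $K$, it is smooth along $\epsilon(K)$. We claim that $K$ is then a chart.
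Let $a\in K(C)$, and let $Y'$ be a lift to $C'$ of the induced family. Since $U$ is a
chart, $Y'$ is induced, as a lift, by some $b\in U(C')$ extending $a$. By smoothness, the
$C$-point $\epsilon(a)$ of $K\times_\cM U$ extends to a $C'$-point above $b$. The first
component of this point is an element of $K(C')$ which extends $a$ and induces the lift
$Y'$. So $K$ is a chart without boundary, and its family is versal.

Given two families as in the theorem, versality provides morphisms between the germs of
their bases in both directions, compatible with the families. They are bijective on
tangent spaces. The two composites thus induce surjective, hence bijective, endomorphisms
of the completed local rings. So both morphisms are \'etale at a rational point, and they
are isomorphisms of germs.
\end{proof}

\begin{remark}
Families also satisfy descent for the \'etale topology, as is usually required of an
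Artin stack. Indeed, locally an \'etale cover is refined by a finite \'etale surjection
$S'\to S$ of affinoids. A descent datum on a family over $S'$ is a closed \'etale
equivalence relation on its total space, so the quotient exists by \cite[Thm.~1.2.2]{CT}.
It is separated, compact and flat over $S$, and it has no boundary over $S$ by (R1).
\end{remark}

\begin{remark}
The pairs $(R,\fX)$ do not depend on $k$. If $Y$ is a proper space over a complete
extension $L$ of $k$, then the proof of Proposition \ref{prop:cover}, applied over $L$,
exhibits $Y$ as the fiber at an $L$-valued point of one of the $k$-spaces $U(A,X)$. So the
single family of Theorem \ref{thm:M}\,b) has among its fibers all proper spaces over all
complete extensions of $k$.
\end{remark}

\end{document}
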